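# Uniform sparse recovery from O(k log N) random Fourier samples, for k up to exp((log N)^{1/6})

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(k(\log N+\log^6k))$ random rows of the $N\times N$ discrete Fourier matrix allow stable recovery of all $k$-sparse vectors by $\ell_1$ minimization. This establishes the conjectured optimal bound $O(k\log N)$ for every $N$ and all $k\le\exp((\log N)^{1/6})$. We also show that a random Cayley sum graph on $\mathbb Z_N$ is quasirandom down to sets of the optimal size $O(\log N)$. Both results come from an approximation theorem with a sparsity prior that charges for the additive dimension of a set of frequencies instead of its cardinality.

## 1. Introduction

### Previous results

How many random Fourier coefficients does $\ell_1$ minimization need in order to recover every $k$-sparse vector in $\mathbb C^N$? Rudelson and Vershynin [RV] call this the central remaining problem for Fourier measurements, and they state the conjectured answer $O(k\log N)$. The successive upper bounds, up to constants, are as follows.

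| Source | Samples |
|---|---|
| Candès–Tao [CT] | $k\log^6N$ |
| Rudelson–Vershynin [RV] | $k\log N\log^2k\,\log(k\log N)$ |
| Cheraghchi–Guruswami–Velingker [CGV] | $k\log N\log^3k$ |
| Bourgain [Bo] | $k\log^2N\log k$ |
| Haviv–Regev [HR] | $k\log N\log^2k$ |
| Burstein–Iosevich–Krause [BIK], 2026 | $k\log(eN/k)\log k$ |

All these bounds also hold for the Walsh matrix, which is the Fourier matrix of $\mathbb Z_2^n$. For that matrix the last bound is sharp when $\min(k,N/k)\ge(\log_2N)^{12}$ [BLLMR]. A proof of the conjecture must therefore use the arithmetic of the cyclic group.

### New results

Let $G$ be an abelian group of order $N\ge2$ generated by $d$ elements. The discrete Fourier matrix is the case $G=\mathbb Z_N$, $d=1$. For $x\in\mathbb C^G$ and a character $\chi\in\widehat G$, put
$$f_x(\chi)=\sum_{a\in G}x_a\chi(a).$$
Let $\chi_1,\dots,\chi_m$ be independent uniform characters, and let $\Phi x=m^{-1/2}(f_x(\chi_i))_{i\le m}$. The constants $c,C$, and those implicit in $\lesssim$, are absolute.

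**Theorem 1.** Let $K\ge2$ and $m\ge CK(\log N+d\log^6K)$. With probability at least $1-4e^{-cm/K}$,
$$\|\Phi x\|_2^2\ge\tfrac1{1200}\|x\|_2^2\qquad\text{for all $x$ with }\|x\|_1\le\sqrt K\,\|x\|_2 .$$

**Corollary 2.** Let $k\ge2$ and $m\ge Ck(\log N+d\log^6k)$. With probability at least $1-4e^{-cm/k}$, the following holds for all $x,y,\eta$ with $\|\Phi x-y\|_2\le\eta$. Every minimizer $x^\sharp$ of $\|z\|_1$ subject to $\|\Phi z-y\|_2\le\eta$ satisfies
$$\|x^\sharp-x\|_2\le k^{-1/2}\min_{|\operatorname{supp}z|\le k}\|x-z\|_1+70\eta .$$

Thus **the conjecture holds for every $N$ and all $k\le\exp((\log N)^{1/6})$.** In this range we remove the factor $\log k$ from [BIK]. The resulting order is optimal among all measurement matrices, since $\ell_1$ recovery requires $\Omega(k\log(N/k))$ rows [FR, Chapter 10]. Exact recovery is preserved when rows are added, so it also holds for a uniformly random set of $m\le N$ distinct rows.

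We do not prove the conjecture for larger $k$, although our bound improves on [BIK] whenever $k\to\infty$ and $\log k=o((\log N)^{1/5})$. We also do not prove the upper restricted isometry inequality, which recovery does not need.

Our second result concerns random Cayley sum graphs, the random model for the Paley graph conjecture.

**Theorem 3.** Let $(\epsilon_u)_{u\in G}$ be independent uniform signs and let $k\ge2$ be an integer. With probability at least $1-1/N$, all $A,B\subset G$ with $|A|,|B|\ge k$ satisfy
$$\frac1{|A||B|}\Big|\sum_{a\in A,\,b\in B}\epsilon_{a+b}\Big|\le C\sqrt{\frac{\log N+d\log^6k}{k}} .$$

In $\mathbb Z_N$, for fixed $\varepsilon$, all sets of size at least $C\varepsilon^{-2}\log N$ therefore have bias at most $\varepsilon$. The order $\log N$ is optimal, because every $N\times N$ sign matrix has a constant square submatrix of side $c\log N$.

Earlier sufficient sizes were $\log^{2+\delta}N$ (Mrazović [Mr]) and $\log N(\log\log N)^{O(1)}$ (Konyagin–Shkredov [KS]). At size $C\log N$, Green [Gr] and Green–Morris [GM] excluded cliques. Green also showed that cliques of size $c\log N\log\log N$ occur in $\mathbb Z_2^n$, so no bound valid for all groups can reach $\log N$.

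### Method

Alquier and Lounici [AL], building on Catoni and on Dalalyan and Tsybakov, combine three tools to study sparse regression: a prior that charges a logarithm for each active coordinate, exponential weights, and an exponential moment inequality integrated against the prior. Our proof of Theorem 1 also uses exponential weights, and its union bound weighted by a prior resembles their inequality. Our prior charges $\log N$ only for *additively independent* frequencies, and a power of $\log k$ for each of the others.

Functions on $\widehat G$ are normed with respect to the uniform probability $\lambda$. Thus $\|f_x\|_2=\|x\|_2$ and $\|f_x\|_\infty\le\|x\|_1$. Throughout, $h_j=2^{-j}$.

**Theorem 4 (oracle inequality).** Let $L\ge2$ be an integer and $H=\log N+dL^6$. There is a finitely supported probability $\Pi$ on functions $\widehat G\to[0,1]$ with the following property. Write $\ell(F)=\log(1/\Pi(F))$. If $2^{-L}\le\sigma^2\le1$, $\|x\|_1\le1$ and $\|x\|_2\le\sigma$, then there are $F_0,\dots,F_{2L}$ with
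$$\sum_{j=0}^{2L}h_j\,\ell(F_j)\le C_0H,\qquad \sum_{j=0}^{2L}h_j^{-1}\big\|F_j-|f_x|^2\big\|_2^2\le C_0\sigma^2 ,$$
where $C_0\ge1$ is absolute.

Sections 2 and 3 prove Theorem 4. Section 4 derives Theorem 1 by running exponential weights inside the level sets of the $F_j$. Section 5 proves Theorem 3.

Let $\mathsf U$ denote the fourth roots of unity. If $\|z\|_1\le1$ and $z$ is supported in $S\ne\emptyset$, there is a random pair $(\xi,a)\in\mathsf U\times S$ with
$$z=2\,\mathbb E[\xi\,\delta_a].\tag{1}$$
To see this, split the real and imaginary parts by sign, and divide the unused probability equally between $(1,a_0)$ and $(-1,a_0)$ for some $a_0\in S$.

## 2. Additive energy and dimension

The main new estimate is Proposition 7, a multiscale relative of Freiman's dimension lemma. We start with a form of the radial isotropic position of Barthe [Ba] and Forster [Fo]. For another use of isotropic position in bounding additive energy, see [MSZ].

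**Lemma 5.** Let $(v_i)$ be a finite family of nonzero vectors in a finite-dimensional real space. Let $c_i\ge0$ satisfy $\sum_{v_i\in Y}c_i\le\dim Y$ for every subspace $Y$. Then there is an inner product in which
$$\sum_ic_i\langle v_i/|v_i|,e\rangle^2\le2|e|^2\quad\text{for all }e.$$

*Proof.* Work in $\mathbb R^D$. For matrices $0\prec Q\preceq I$, let
$$\Psi(Q)=\sum_ic_i\log\langle v_i,Qv_i\rangle-2\log\det Q .$$
We first show that $\Psi$ attains its minimum. Linear independence survives small perturbations. So there is $\gamma>0$ such that, for every subspace $Y$, the $v_i$ at distance less than $\gamma$ from $Y$ span a space of dimension at most $\dim Y$. Their total weight is then at most $\dim Y$.

Let $q_1\le\dots\le q_D\le1$ be the eigenvalues of $Q$, and let $Y_l$ be the span of the first $l$ eigenvectors. Let $l(i)\ge1$ be least with $\operatorname{dist}(v_i,Y_{l(i)})<\gamma$. Then $\langle v_i,Qv_i\rangle\ge\gamma^2q_{l(i)}$, and $\sum_{l(i)\le l}c_i\le l$ for each $l$. Summation by parts gives $\sum_ic_i\log q_{l(i)}\ge\log\det Q$. Hence $\Psi(Q)\ge-\log\det Q-\text{const}$, and a minimizer $Q$ exists.

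For a unit vector $e$ and $0\le s<1$, the matrix $Q^{1/2}(I-see^{\top})Q^{1/2}$ is admissible. Differentiating $\Psi$ at $s=0$ gives
$$\sum_ic_i\frac{\langle Q^{1/2}v_i,e\rangle^2}{|Q^{1/2}v_i|^2}\le2 .$$
Use the inner product $\langle\cdot,Q\,\cdot\rangle$. ∎

**Lemma 6.** Let $(y_a)$ be a finite family of points in Euclidean space. Put $e_{ab}=(y_a-y_b)/|y_a-y_b|$, or $e_{ab}=0$ if $y_a=y_b$. Let $g_{ab}=g_{ba}\ge0$ vanish when $y_a=y_b$, and suppose that
$$\sum_bg_{ab}^2\langle e_{ab},e\rangle^2\le2|e|^2\quad\text{for all }a,e.$$
Then $\sum_{a,b}w_aw_bg_{ab}\le50\|w\|_1\|w\|_2$ for all $w\ge0$.

*Proof.* We may assume that $w$ is a probability vector with positive entries. Let $\beta_a(c)$ be the $w$-mass of the closed ball with centre $y_a$ and radius $|y_a-y_c|$. Since $w\{c:\beta_a(c)\le t\}\le t$,
$$\sum_cw_c\,\beta_a(c)^{-\alpha}\le\frac1{1-\alpha}\qquad(0<\alpha<1).\tag{2}$$
Define
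$$q_{ab}=\sum_cw_c\,\beta_a(c)^{-1/2}\langle e_{ab},e_{ac}\rangle^2.$$
The hypothesis and (2) give $\sum_bg_{ab}^2q_{ab}\le4$.

Fix $a,b$ with $\rho=|y_a-y_b|>0$, and let $t_s=w\{c:|y_c-y_b|\le s\rho\}$. If $|y_c-y_b|\le s\rho$, then both $\beta_a(c)$ and $\beta_b(c)$ are at most $t_{s+2}$. For such $c$, the identity $\rho=\langle y_a-y_c,e_{ab}\rangle+\langle y_b-y_c,e_{ba}\rangle$ and Cauchy–Schwarz give
$$\langle e_{ab},e_{ac}\rangle^2+\langle e_{ba},e_{bc}\rangle^2\ge\frac1{(s+1)^2+s^2}.$$
Take $s=1$ and $s=3$, and use $t_5\le1$. This yields
$$q_{ab}+q_{ba}\ge\tfrac1{25}\max\{t_1t_3^{-1/2},\,t_3\}\ge\tfrac1{25}t_1^{2/3}=\tfrac1{25}\beta_b(a)^{2/3}.$$
By symmetry, we lose at most a factor $2$ by summing only over pairs with $q_{ab}\ge q_{ba}$. Cauchy–Schwarz and (2) now give
$$\sum_{a,b}w_aw_bg_{ab}\le2\Big(\sum_{a,b}w_ag_{ab}^2q_{ab}\Big)^{1/2}\Big(50\sum_{a,b}w_b^2w_a\beta_b(a)^{-2/3}\Big)^{1/2}\le4\sqrt{150}\,\|w\|_2 .\qquad∎$$

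Let $S\subset G$ and let $V$ be a finite-dimensional real space. A map $\pi:S\to V$ is a *Freiman homomorphism* if $\pi(a)-\pi(b)$ depends only on $u=a-b$. We then write this difference as $\bar\pi(u)$. For $z$ supported in $S$ and a subspace $W\subset V$, define
$$\omega_W(\chi)=\sum_{\mathcal C\in V/W}\Big|\sum_{a:\,\pi(a)\in\mathcal C}z_a\chi(a)\Big|^2 .$$

**Proposition 7.** Let $\pi$ be a Freiman homomorphism, $\sigma>0$, $\|z\|_2\le\sigma$, and $\kappa=\sum_{\pi(a)\ne0}|z_a|$. There are subspaces $W_j\subset V$ with
$$\sum_{j\in\mathbb Z}\Big(h_j\dim W_j+\frac{\||f_z|^2-\omega_{W_j}\|_2^2}{h_j\sigma^2}\Big)\le312\,\kappa .$$

*Proof.* For $u\in S-S$, put $r(u)=\sum_{a-b=u}|z_a||z_b|$. By Parseval,
$$\||f_z|^2-\omega_W\|_2^2\le\mathcal E(W):=\sum_{\bar\pi(u)\notin W}r(u)^2 .$$
Let $t_j=h_j^2\sigma^2$, and let $W_j$ minimize $t_j\dim W+\mathcal E(W)$.

These subspaces are nested, by the usual argument for submodular functions. Indeed, term by term,
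$$\mathcal E(W\cap W')+\mathcal E(W+W')\le\mathcal E(W)+\mathcal E(W').$$
Compare $W_{j-1}$ with $W_{j-1}\cap W_j$, compare $W_j$ with $W_{j-1}+W_j$, and add the two inequalities. The result is
$$(t_{j-1}-t_j)\big(\dim W_{j-1}-\dim(W_{j-1}\cap W_j)\big)\le0,$$
so $W_{j-1}\subset W_j$. Moreover $W_j=\{0\}$ for very negative $j$, and $\mathcal E(W_j)=0$ for large $j$.

If $r(u)>0$ and $\bar\pi(u)\in W_j\setminus W_{j-1}$, set $g(u)=r(u)/\sqrt{t_{j-1}}$. For all other $u$, set $g(u)=0$. Given a subspace $Y$, comparing $W_{j-1}$ with $W_{j-1}+(Y\cap W_j)$ gives
$$\sum_{\bar\pi(u)\in Y\cap(W_j\setminus W_{j-1})}g(u)^2\le\dim(Y\cap W_j)-\dim(Y\cap W_{j-1}).$$
Summing over $j$,
$$\sum_{\bar\pi(u)\in Y}g(u)^2\le\dim Y.\tag{3}$$

Apply Lemma 5 to the nonzero vectors $\bar\pi(u)$ with weights $g(u)^2$. For fixed $a$ the differences $a-b$ are distinct. Hence $y_a=\pi(a)$ and $g_{ab}=g(a-b)$ satisfy the hypotheses of Lemma 6. We split the sum
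$$\sum_ur(u)g(u)=\sum_{a,b}|z_a||z_b|g(a-b)$$
into three parts.

- Pairs with $\pi(a)\neq0$ and $\pi(b)\ne0$ contribute at most $50\kappa\sigma$, by Lemma 6.
- If $\pi(a)\ne0$, then (3) for the line through $\pi(a)$ gives $\sum_{\pi(b)=0}g(a-b)^2\le1$. So pairs with exactly one image zero contribute at most $2\kappa\sigma$.
- Pairs with both images zero contribute nothing.

Put $\mu_j=\mathcal E(W_{j-1})-\mathcal E(W_j)$. Since $\sum_ur(u)g(u)=\sum_j\mu_j/(2h_j\sigma)$, we obtain
$$\sum_j\mathcal E(W_j)/h_j=\sum_j\mu_j/h_j\le104\,\kappa\sigma^2 .$$
Finally, minimality of $W_j$ gives $t_j(\dim W_j-\dim W_{j-1})\le\mu_j$. Therefore
$$\sum_jh_j\dim W_j=2\sum_jh_j(\dim W_j-\dim W_{j-1})\le208\,\kappa .\qquad∎$$

## 3. The prior

Fix $L\ge2$ and put $p=2L$. For $T\subset G$, let $[T]$ be the set of sums of at most $p$ elements of $T\cup(-T)$. Repetitions are allowed, and $0\in[T]$.

### Two lemmas

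The first lemma is a fractional version of the extraction of dissociated sets using Rudin's inequality; compare [SY].

**Lemma 8.** For every $x\in\mathbb C^G$ and integer $n\ge1$ there are a set $T$ with $|T|<n$ and a vector $z$ supported in $[T]$, with $z_a\in[0,1]\cdot x_a$ for all $a$, such that
$$\|f_x-f_z\|_p\le4\sqrt{p/n}\,\|x-z\|_1 .$$

*Proof.* Call a sequence $a_1,\dots,a_n$ *free* if $a_r\notin[\{a_1,\dots,a_{r-1}\}]$ for every $r$. Given a free sequence and numbers $|\zeta_r|=1$, let $Z_r=\sum_{l\le r}\operatorname{Re}(\zeta_l\chi(a_l))$, with $\chi$ uniform.

Freeness gives $\mathbb E\,Z_{r-1}^{p-1}(Z_r-Z_{r-1})=0$. If $\|Z_{r-1}\|_p\le B$ and $B\ge p$, Taylor's formula gives
$$\mathbb EZ_r^p\le B^p+\tbinom p2(B+1)^{p-2}\le B^p+\tfrac32p^2B^{p-2}\le(B^2+3p)^{p/2}.$$
By induction, $\|Z_n\|_p\le\min\{n,\sqrt{p^2+3pn}\}\le2\sqrt{pn}$. The same holds for imaginary parts, so $\|\sum_r\zeta_r\chi(a_r)\|_p\le4\sqrt{pn}$.

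Start with $z=x$. While $\operatorname{supp}z$ contains a free sequence of length $n$, subtract from $z$ the vector $w\sum_r(z_{a_r}/|z_{a_r}|)\delta_{a_r}$, where $w=\min_r|z_{a_r}|$. This vector has $\ell_1$ norm $wn$, and its transform has $L_p$ norm at most $4w\sqrt{pn}$. Each step shrinks the support, so the process stops. Take for $T$ a maximal free sequence in the final support. ∎

Call $(u_1,\dots,u_n)\in G^n$ *$\rho$-simple* if there are $\tau\in G^n$ and vectors $b_1,\dots,b_n,v_1,\dots,v_n\in\mathbb Z^n$, each of $\ell_1$ norm at most $8L$, such that
$$b_r\cdot\tau=0,\qquad v_r\cdot\tau=u_r\quad(r\le n),\qquad\dim\operatorname{span}_{\mathbb R}\{b_r,v_r\}_r\le\dim\operatorname{span}_{\mathbb R}\{b_r\}_r+\rho .$$
The next count is in the spirit of Green's counting by Freiman dimension [Gr]. It is the only place where $d$ enters.

**Lemma 9.** There are at most $N^\rho(2n+1)^{16Ln}(8L)^{dn}$ $\rho$-simple $n$-tuples.

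*Proof.* There are at most $(2n+1)^{16Ln}$ choices of the $2n$ vectors. Fix one choice, and let $\Gamma$ be the lattice they generate. The tuple is determined by the homomorphism $\Gamma\to G$, $v\mapsto v\cdot\tau$, which vanishes on the $b_r$.

Choose a real basis of the span of $\Gamma$ consisting of some $b_r$ and at most $\rho$ of the $v_r$. Let $\Gamma'$ be the lattice this basis generates. Integer lattices have covolume at least $1$, so Hadamard's inequality gives $|\Gamma/\Gamma'|\le(8L)^n$.

The restriction of the homomorphism to $\Gamma'$ has at most $N^\rho$ possibilities. Two extensions of the same restriction differ by an element of $\operatorname{Hom}(\Gamma/\Gamma',G)$. This group has at most $|\Gamma/\Gamma'|^d$ elements, because $G$ embeds in $(\mathbb R/\mathbb Z)^d$. ∎

### Proof of Theorem 4

**Step 1: definition of $\Pi$.** For $0\le j\le2L$, define the integer $i(j)$ by $L^{i(j)}\le2^j<L^{i(j)+1}$. Put $n_j=128L^{i(j)+3}$ and $\gamma_j=\sqrt{h_j/L}$. Then
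$$128L^2\le n_jh_j\le128L^3,\qquad\log n_j\lesssim L.\tag{4}$$
With $n=n_j$, let $\mathcal F_{j,\rho}$ consist of the functions
$$F(\chi)=\min\Big\{1,\ \Big(\frac2n\Big(\sum_{P\in\mathcal P}\Big|\sum_{r\in P}\xi_r\chi(u_r)\Big|^2\Big)^{1/2}-\gamma_j\Big)_+^2\Big\},\tag{5}$$
where $\mathcal P$ is a partition of $\{1,\dots,n\}$, each $\xi_r\in\mathsf U$, and $(u_r)$ is $\rho$-simple.

The prior chooses $j$ uniformly, then $\rho\in\{0,\dots,n_j\}$ uniformly, then $F\in\mathcal F_{j,\rho}$ uniformly. There are at most $(4n)^n$ choices of $\mathcal P$ and $\xi$. So Lemma 9 and (4) give
$$h_j\,\ell(F)\le h_j\rho\log N+CdL^5\qquad(F\in\mathcal F_{j,\rho}).\tag{6}$$

**Step 2: reduction to short sums.** Fix $x$ and $\sigma$. Let $I=i(2L)+3$ and $z^{I+1}=x$. For $i=I,\dots,0$, apply Lemma 8 to $z^{i+1}$ with $n=L^i$, obtaining $z^i$ and $T_i$. Set $z^{-1}=0$ and $T_{-1}=\emptyset$. The $\ell_1$ norms of the successive differences sum to $\|x\|_1\le1$. Hence
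$$\|f_x-f_{z^i}\|_p^2\le32L^{1-i}.$$

Let $z=z^{i(j)+3}$. The function $g=(|f_x|+|f_z|)^2$ has $\|g\|_1\le4\sigma^2$ and $\|g\|_\infty\le4$. Therefore $\|g\|_{L/(L-1)}\le4\sigma^{2-2/L}\le8\sigma^2$. Hölder's inequality gives
$$\big\||f_x|^2-|f_z|^2\big\|_2^2\le8\sigma^2\|f_x-f_z\|_p^2\le256\,h_j\sigma^2/L.\tag{7}$$

**Step 3: a real model.** We treat together all $j$ with the same value $i(j)=i$. They share $z=z^{i+3}$ and $n=n_j$.

Let $\tau\in G^n$ list $T_{i-1}$, then $T_{i+3}$, then zeros. Put $S=[T_{i-1}]\cup[T_{i+3}]$. For each $a\in S$ choose $v(a)\in\mathbb Z^n$ with $\|v(a)\|_1\le2L$ and $v(a)\cdot\tau=a$. When $a\in[T_{i-1}]$, use only the first $|T_{i-1}|$ coordinates.

Let $R$ be the real span of $\{b\in\mathbb Z^n:\|b\|_1\le8L,\ b\cdot\tau=0\}$. Let $V$ be the quotient of $\mathbb R^n$ by the span of $R$ and the first $|T_{i-1}|$ coordinate vectors. Let $\pi(a)$ be the image of $v(a)$ in $V$.

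If $a-b=a'-b'$ with all four elements in $S$, then $v(a)-v(b)-v(a')+v(b')\in R$. So $\pi$ is a Freiman homomorphism. It vanishes on $[T_{i-1}]$, which contains the support of $z^{i-1}$. Thus
$$\kappa_i:=\sum_{\pi(a)\ne0}|z_a|\le\|z^{i+3}-z^{i-1}\|_1,\qquad\text{and so}\qquad\sum_i\kappa_i\le4 .$$
Apply Proposition 7 for each $i$, and keep the subspaces $W_j$ with $i(j)=i$. Write $\omega_j$ for the corresponding functions $\omega_{W_j}$. Together with (7), this gives
$$\sum_{j=0}^{2L}h_j\dim W_j\lesssim1,\qquad\sum_{j=0}^{2L}h_j^{-1}\big\||f_x|^2-\omega_j\big\|_2^2\lesssim\sigma^2.\tag{8}$$

**Step 4: discretization.** Fix $j$. We use Maurey's empirical method. Write $\omega_j=|\Psi|^2$, where
$$\Psi(\chi)=\Big(\sum_{\pi(a)\in\mathcal C}z_a\chi(a)\Big)_{\mathcal C\in V/W_j}$$
is a Euclidean vector. We have $|\Psi|\le1$ and $\int|\Psi|^2d\lambda\le\sigma^2$. Draw $n$ independent pairs $(\xi_r,a_r)\in\mathsf U\times S$ as in (1), and set
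$$\widetilde\Psi(\chi)=\frac2n\sum_r\xi_r\chi(a_r)\,\delta_{\pi(a_r)+W_j},\qquad F_j=\min\{1,(|\widetilde\Psi|-\gamma_j)_+^2\}.$$
For each $\chi$ we have $\mathbb E|\widetilde\Psi-\Psi|\le2/\sqrt n\le\gamma_j/2$. The bounded differences inequality and (4) give
$$\mathbb P\big(|\widetilde\Psi-\Psi|>\gamma_j\big)\le e^{-n\gamma_j^2/32}\le e^{-4L}\le h_j\sigma^2/L .$$
Off this event, $0\le\omega_j-F_j\le4\gamma_j|\Psi|$. On it, $|\omega_j-F_j|\le1$. So some outcome satisfies
$$\|\omega_j-F_j\|_2^2\le17\,h_j\sigma^2/L .$$
Fix such an outcome. With (8), this proves the second inequality of the theorem.

To prove the first, partition the indices $r$ according to the coset $\pi(a_r)+W_j$. Let $r^*$ be the first index in the class of $r$, and put $u_r=a_r-a_{r^*}$. Then $F_j$ has the form (5).

Take $v_r=v(a_r)-v(a_{r^*})$. Take for the $b_r$ a basis of $R$ chosen from its defining vectors, padded with zeros. The image of each $v_r$ in $V$ lies in $W_j$. Hence $(u_r)$ is $\rho_j$-simple, where $\rho_j=\dim W_j+|T_{i-1}|\le n$.

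Since $h_j|T_{i(j)-1}|\le1/L$, (8) gives $\sum_jh_j\rho_j\lesssim1$. Summing (6) over $j$ completes the proof. ∎

## 4. Exponential weights and recovery

### Proof of Theorem 1

The use of amplitude levels goes back to [Bo, HR]. Steps 2–4 use the device of [BIK], which controls exponential-weights corrections on a double sample by one entropy budget shared across levels. Our change is to make the corrections only inside sets supplied by Theorem 4. A correction then costs $O(1)$ to record, instead of $\log K$.

Put $\sigma^2=1/K$, $M=m/K$, $A=320C_0$, $L=\lceil\log_2(4AK)\rceil$ and $\eta_j=Ah_j$. The hypothesis says that $M$ exceeds a large constant times $H$. By homogeneity, we consider only vectors with $\|x\|_2=\sigma$ and $\|x\|_1\le1$.

**Step 1: level sets.** For each such $x$, fix functions $F_0,\dots,F_{2L}$ from Theorem 4, and write $F=|f_x|^2$. Define
$$E_j=\{F_j\ge\eta_j\}\setminus\bigcup_{l<j}\{F_l\ge\eta_l\},\qquad D_j=\{|F_j-F|>\eta_j/2\},$$
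$$\phi=\sum_j\eta_j1_{E_j},\qquad\psi=\sum_j\eta_j1_{E_j\setminus D_j}.$$
Chebyshev's inequality gives $\sum_j\eta_j\lambda(D_j)\le4C_0\sigma^2/A=\sigma^2/80$. The sets $E_j$ are disjoint, and $F\ge\eta_j/2$ on $E_j\setminus D_j$. Hence $\psi\le2F\le2$ and $\int\phi\,d\lambda\le3\sigma^2$.

The disjoint sets $B_j=\{2\eta_j\le F<4\eta_j\}$ cover $\{F\ge\sigma^2/2\}$, so $\sum_j\eta_j\lambda(B_j)\ge\sigma^2/8$. A point of $B_j\setminus D_j$ lies in some $E_l$ with $l\le j$, so $\phi\ge\eta_j$ there. Consequently
$$\int\psi\,d\lambda\ge\int\phi\,d\lambda-\frac{\sigma^2}{80}\ge\frac{\sigma^2}8-\frac{2\sigma^2}{80}=\frac{\sigma^2}{10}.$$

Take an independent *ghost* sample of $m$ characters. For fixed $x$ and $M\ge320$, the inequalities of Chebyshev and Markov show that, with probability at least $1/2$,
$$\sum_{\text{ghost}}\psi\ge M/20\qquad\text{and}\qquad\sum_{\text{ghost}}\phi\le12M.\tag{9}$$

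**Step 2: a PAC-Bayesian inequality.** Generate the two samples by drawing $\chi_1,\dots,\chi_{2m}$ and then tossing a fair coin for each pair $\{i,i+m\}$ to decide which index is real and which is ghost. Condition on the $2m$ characters.

For $I\subset\{1,\dots,2m\}$, let $R(I)$ and $R'(I)$ count its real and ghost indices. Since $(e^{1/3}+e^{-2/3})/2\le1$, we have $\mathbb E\,e^{(R'(I)-2R(I))/3}\le1$.

Let $Q$ be any measure of mass at most one on subsets that does not depend on the coins. Integrate against $Q$ and apply Markov's inequality. With probability at least $1-2e^{-y}$, every $I$ satisfies
$$R'(I)\le2R(I)+3\log\frac1{Q(I)}+3y,\qquad R(I)\le2R'(I)+3\log\frac1{Q(I)}+3y.\tag{10}$$

**Step 3: exponential weights.** For a probability $\nu$ on $\mathsf U\times G$, write $f^\nu(\chi)=2\,\mathbb E_\nu[\xi\chi(a)]$. By (1), $f_x=f^{\nu_*}$ for some $\nu_*$. Let $O_j=\{i\le2m:\chi_i\in E_j\}$.

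Start from the uniform $\nu$ and run stages $j=0,\dots,2L$. At stage $j$, while some $(i,\zeta)\in O_j\times\mathsf U$ satisfies
$$\operatorname{Re}\big(\zeta\,(f_x-f^\nu)(\chi_i)\big)>\sqrt{\eta_j}/8,$$
replace $\nu$ by the probability proportional to $\nu e^{\beta X}$. Here $X(\xi,a)=2\operatorname{Re}(\zeta\xi\chi_i(a))\in[-2,2]$ and $\beta=\sqrt{\eta_j}/32$.

By Hoeffding's lemma, this update decreases $\mathrm{KL}(\nu_*\|\nu)$ by
$$\beta\,\mathbb E_{\nu_*}X-\log\mathbb E_\nu e^{\beta X}\ge\beta\sqrt{\eta_j}/8-2\beta^2=\eta_j/512 .$$
The initial divergence is at most $\log(4N)$. So every stage ends, and the numbers $s_j$ of updates satisfy
$$\sum_j\eta_js_j\le512\log(4N).\tag{11}$$

At the end of stage $j$, we have $|f_x-f^\nu|(\chi_i)\le\sqrt{\eta_j}/5$ for all $i\in O_j$. With this $\nu$, define
$$I_j=\{i\in O_j:|f^\nu(\chi_i)|\ge\sqrt{\eta_j}/2\}.$$
These sets are disjoint, and
$$\chi_i\in E_j\setminus D_j\ \Longrightarrow\ i\in I_j\ \Longrightarrow\ F(\chi_i)\ge\eta_j/12.\tag{12}$$

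**Step 4: the choice of $Q$.** The updates commute. So, given the characters, $I_j$ is determined by $F_0,\dots,F_j$ and the number of times each pair $(i,\zeta)$ was used. Set $\gamma=10^{-5}$, and define $Q$ by the following procedure, which does not involve $x$.

1. Choose $j\in\{0,\dots,2L\}$ with weight $2^{-j-1}$.
2. Draw $F_0,\dots,F_j$ independently from $\Pi$. These determine $O_0,\dots,O_j$.
3. Give each pair in $\bigcup_{l\le j}O_l\times\mathsf U$ an independent multiplicity, equal to $s\ge0$ with probability $(1-\gamma)\gamma^s$.
4. Output either $O_j$ or the resulting set $I_j$, with equal probability.

For the sets belonging to any $x$, we then have
$$\log\frac1{Q(O_j)}\le j+2+\sum_{l\le j}\ell(F_l),$$
$$\log\frac1{Q(I_j)}\le j+2+\sum_{l\le j}\Big(\ell(F_l)+s_l\log\frac1\gamma+8\gamma|O_l|\Big).$$

**Step 5: conclusion.** Suppose that (10) holds and that $x$ satisfies (9). We will multiply (10) by $\eta_j$ and sum over $j$, using $\sum_{j\ge l}\eta_j\le2\eta_l$ and Theorem 4. The second inequality in (10), applied to $O_j$, gives
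$$\sum_j\eta_j|O_j|\le3\sum_{\text{ghost}}\phi+C(H+y)\le36M+C(H+y).$$
The first inequality, applied to $I_j$ and combined with (11) and (12), now gives
$$\frac M{20}\le\sum_j\eta_jR'(I_j)\le2\sum_j\eta_jR(I_j)+1728\gamma M+C(H+y).$$
Here $1728\gamma\le1/50$. Take $y=cM$ with $c$ small, so that $C(H+y)\le M/100$. Then $\sum_j\eta_jR(I_j)\ge M/100$, and (12) yields
$$\sum_{\text{real}}|f_x|^2\ge\frac M{1200}=\frac{m\|x\|_2^2}{1200}.$$

If the real sample violates the theorem, choose a violating $x$ as a function of that sample. With conditional probability at least $1/2$, the ghost sample satisfies (9) for this $x$. In that case (10) must fail. The probability of a violation is therefore at most $4e^{-cM}$. ∎

### Proof of Corollary 2

Apply Theorem 1 with $K=16k$. Let $v=x^\sharp-x$, so that $\|\Phi v\|_2\le2\eta$. Let $S$ index the $k$ largest entries of $x$. From $\|x^\sharp\|_1\le\|x\|_1$ we get $\|v_{S^c}\|_1\le\|v_S\|_1+2\|x_{S^c}\|_1$, and hence
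$$\|v\|_1\le2\sqrt k\,\|v\|_2+2\|x_{S^c}\|_1 .$$
If $\|v\|_1>4\sqrt k\,\|v\|_2$, this gives $\|v\|_2\le\|x_{S^c}\|_1/\sqrt k$. Otherwise Theorem 1 gives $\|v\|_2\le35\|\Phi v\|_2\le70\eta$. ∎

## 5. Proof of Theorem 3

By averaging over subsets, we may assume $|A|=|B|=k$. For $F:\widehat G\to\mathbb C$, let
$$X(F)=\sum_u\epsilon_u\int F(\chi)\overline{\chi(u)}\,d\lambda(\chi).$$
Parseval and Hoeffding's inequality give $\mathbb P(|X(F)|>2\|F\|_2\sqrt s)\le4e^{-s}$.

For $\zeta\in\mathsf U$, put $x_\zeta=(1_A+\zeta1_{-B})/(2k)$. By polarization,
$$k^{-2}\sum_{a\in A,\,b\in B}\epsilon_{a+b}=\sum_{\zeta\in\mathsf U}\zeta\,X(|f_{x_\zeta}|^2).$$
There are at most $4N^{2k}$ such vectors $x$. Each has $\|x\|_1\le1$ and $\|x\|_2\le\sigma:=k^{-1/2}$. Apply Theorem 4 to each, with $L=\lceil\log_2k\rceil+1$. Write $\ell_j=\ell(F_j)$, and set $F_{-1}=0$, $\ell_{-1}=0$ and $y=\log(12N)$.

Take three union bounds: over single functions with weights $\Pi$, over pairs with weights $\Pi\otimes\Pi$, and over the vectors $x$. With probability at least $1-1/N$, for all these $x$ and all $0\le j\le L$,
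$$|X(F_j-F_{j-1})|\le2\|F_j-F_{j-1}\|_2\sqrt{\ell_j+\ell_{j-1}+y},$$
$$\big|X(|f_x|^2-F_L)\big|\le2\big\||f_x|^2-F_L\big\|_2\sqrt{\log(4N^{2k})+y}\lesssim\sigma\sqrt{\log N}.$$
The last step uses $h_L\le1/k$.

Since $\||f_x|^2\|_2\le\sigma$, Theorem 4 gives $\sum_jh_j^{-1}\|F_j-F_{j-1}\|_2^2\lesssim\sigma^2$. By Cauchy–Schwarz,
$$\sum_{j=0}^L|X(F_j-F_{j-1})|\lesssim\sigma\Big(\sum_{j=0}^Lh_j(\ell_j+\ell_{j-1}+y)\Big)^{1/2}\lesssim\sigma\sqrt H .$$
Thus $|X(|f_x|^2)|\lesssim\sqrt{H/k}$ for all these $x$, which proves the theorem. ∎
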